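# Subpolynomial growth for the tetrahedral Hilbert transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the simplex Hilbert transform of degree three, truncated to $N$ scales, has norm $O_\varepsilon(N^\varepsilon)$ on $L^4\times L^4\times L^4\times L^4$ for every $\varepsilon>0$. In every degree $n\ge3$ we lower the growth exponent $1-2^{1-n}$ of Durcik, Kovač and Thiele to $1-2^{3-n}+\varepsilon$.

## 1. Introduction

For $x\in\mathbb R^{n+1}$ put $\Sigma x=x_0+\dots+x_n$, and let $x_{\hat\imath}$ be $x$ with the coordinate $x_i$ deleted. The truncated simplex Hilbert transform is
$$\Lambda_{n,r,R}=\int_{r\le|\Sigma x|\le R}\ \prod_{i=0}^nF_i(x_{\hat\imath})\,\frac{dx}{\Sigma x}.$$
Let $1\le p_i\le\infty$ and $\sum1/p_i=1$. Call $\theta$ a *growth exponent* for $(p_i)$ if
$$|\Lambda_{n,r,R}|\le C\Big(\log\frac Rr\Big)^{\theta}\prod_{i=0}^n\|F_i\|_{p_i}\qquad\text{whenever }R\ge2r .$$
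Hölder's inequality gives $\theta=1$. The main open problem is whether $\theta=0$ is possible.

**Previous results.** Zorin-Kranich [ZK], extending Tao [T], proved the bound $o(\log(R/r))$. Durcik, Kovač and Thiele [DKT] obtained $\theta=1-2^{1-n}$ for
$$(p_0,\dots,p_n)=(2^n,2^n,2^{n-1},\dots,2),\tag{1.1}$$
and hence, by symmetry and interpolation, for $p_i=n+1$.

In 2026 OpenAI [O1] obtained $\theta=0$ for $n=2$ and $p_i=3$. The trilinear Hilbert transform, a one-dimensional specialization of the case $n=3$, was bounded in [O2]; see also [H]. For the simplex transform with $n\ge3$ I know of no recorded improvement of [DKT]; compare the account in [DFR]. However, [O1] combined with the elementary step in §7.2 below gives $\theta=1-2^{2-n}$, so I count that exponent as known.

**New results.**

**Theorem 1.** *For every $\varepsilon>0$ and all $R\ge2r$,*
$$|\Lambda_{3,r,R}|\le C_\varepsilon\Big(\log\frac Rr\Big)^{\varepsilon}\,\|F_0\|_4\|F_1\|_4\|F_2\|_4\|F_3\|_4 .$$

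**Theorem 2.** *Let $n\ge3$ and $\varepsilon>0$.*

*(a) The number $1-2^{3-n}+\varepsilon$ is a growth exponent for $p_0=\dots=p_3=2^{n-1}$, $p_i=2^{n-i+1}$ $(4\le i\le n)$, and also for $p_0=\dots=p_n=n+1$.*

*(b) The number $1-2^{2-n}+\varepsilon$ is a growth exponent for the tuple (1.1).*

At $p_i=n+1$ the exponents compare as follows.

| | $n=3$ | $n=4$ | general $n$ |
|---|---|---|---|
| [DKT] | $3/4$ | $7/8$ | $1-2^{1-n}$ |
| deducible from [O1] | $1/2$ | $3/4$ | $1-2^{2-n}$ |
| this paper | $\varepsilon$ | $1/2+\varepsilon$ | $1-2^{3-n}+\varepsilon$ |

We do not prove a uniform bound. The proofs do not use [O1] or [O2].

**Method.** Cut the scales into $K$ blocks. Freezing all but two functions turns the blocks into operators $T_j$. Lemma 3 controls $\sum T_j$ by the square function of the $T_j$, provided that products of the $T_j$ *ordered from coarse to fine* grow slowly. Such products are governed by a simplex form of one degree lower.

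We first pass from degree one to a strong estimate in degree two, in which one function is measured in operator norm. We then pass to degree three. There, each use of Lemma 3 makes one more function square summable over the blocks. Once three functions are, the blocks can be summed with only a logarithmic loss, and we induct on the number of scales.

Lemma 3 is modelled on the Krein–Lax theorem on symmetrizable operators [L] and on the Rademacher–Menshov argument. Splittings into structured and uniform parts were used for this problem in [T, ZK]. Functions of two variables are treated as operators in [KTZ, O1]. We also use the standard factorization argument based on Grothendieck's inequality [P].

## 2. Conventions and two lemmas

It suffices to treat real, bounded Borel functions. From now on $\log=\log_2$ and $N\ge4$. The letter $C$ denotes absolute constants that may change from line to line; subscripts indicate dependence.

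An *admissible family* of length $N$ consists of powers of two $t_1>\dots>t_N$ and real functions $\psi_l\in C^1$ with
$$\operatorname{supp}\psi_l\subset[-t_l,t_l],\qquad\int\psi_l=0,\qquad|\psi_l'|\le t_l^{-2}.$$
Thus $|\psi_l|\le1/t_l$ and $\|\psi_l\|_1\le1$. A family can be lengthened by adding zero kernels. Put
$$\Psi_l(F_0,\dots,F_n)=\int\prod_iF_i(x_{\hat\imath})\,\psi_l(\Sigma x)\,dx .$$

Until §7, all variables lie in $\mathbb T=\mathbb R/\mathbb Z$, and $t_1\le1/8$. Plancherel's theorem and the bound $|\hat\psi_l(k)|\le C\min(t_l|k|,(t_l|k|)^{-1})$ give
$$\sum_k|\hat\psi_l(k)|\le C/t_l,\qquad\sum_{l\le b}|\hat\psi_l(k)|\le C(1+t_b|k|)^{-1}.\tag{2.1}$$

For a function $\Theta(p,q)$, let $\|\Theta\|_{\rm op}$ be the $L^2$ operator norm of the integral operator with kernel $\Theta$. Define
$$\|\Theta\|_{[t]}=t^{-1}\max\{\|\Theta1_Q\|_{\rm op}:\ Q\text{ a dyadic square of side }t\}.$$
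If $P,P'$ are unions of dyadic arcs of length $t$, then Cauchy–Schwarz gives
$$\|\Theta1_{P\times P'}\|_{\rm op}\le\|\Theta\|_{[t]}\sqrt{|P||P'|}.\tag{2.2}$$
Hence $\|\Theta\|_{[t']}\le\|\Theta\|_{[t]}\le\|\Theta\|_\infty$ for $t'\ge t$. Expanding $\psi_l$ in a Fourier series shows that, for every $s$ and every dyadic square $Q$ of side $t_l$,
$$\|\Theta(p,q)\psi_l(p+q+s)1_Q\|_{\rm op}\le C\|\Theta\|_{[t_l]}.\tag{2.3}$$

The *symmetrization* of an operator $W$ is the self-adjoint operator $(f,g)\mapsto(Wg,W^*f)$. A product of symmetrizations acts on each component by an alternating product of operators and adjoints.

**Lemma 3.** *Let $X\ge K\ge2$ and $B\ge1$. Let $T_1,\dots,T_K$ be self-adjoint operators of norm at most $X$ on a real Hilbert space, and let $\|f\|\le1$. For a word $\omega=(j_1<\dots<j_r)$ of length $|\omega|=r$ put*
$$u_\omega=B^{-r}T_{j_r}\cdots T_{j_1}f,\qquad u_\emptyset=f.$$
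*Suppose that for some integer $k\ge0$ and some $S\ge0$:*

*(i) $\sum_{|\omega|\le k}\langle u_\omega,f\rangle^2\le X$;*

*(ii) $\sum_{|\omega|=k+1}\|u_\omega\|^2\le X^{-4}$ (this is vacuous if $k\ge K$);*

*(iii) $\sum_j\|T_jh\|^2\le S^2(\|h\|^2+1/K)$ for all $h=\sum_{|\omega|\le k}c_\omega u_\omega$ with $|c_\omega|\le2X^4\|u_\omega\|$.*

*Then $\sum_j|\langle T_jf,g\rangle|\le C(\log X)^2(KB+S)$ whenever $\|g\|\le1$.*

*Proof.* For $0\le j\le K$ let $\Gamma_j=\sum u_\omega\otimes u_\omega$, summed over words of length at most $k$ with letters at most $j$. These positive operators increase with $j$, and (ii) gives
$$T_j\Gamma_{j-1}T_j\le B^2(\Gamma_j+X^{-4}).$$
Let $n=\lfloor4\log X\rfloor$. Define
$$P_j^m=\Gamma_j(\Gamma_j+2^m)^{-1}\ \ (|m|\le n),\qquad P_j^{-n-1}=1,\qquad E_j^m=P_j^m-P_j^{m+1}.$$
The positive contractions $P_j^m$ increase with $j$. Hence, for every increasing sequence $(j_i)$,
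$$\sum_i\|(P^m_{j_{i+1}}-P^m_{j_i})h\|^2\le\sum_i\langle(P^m_{j_{i+1}}-P^m_{j_i})h,h\rangle\le\|h\|^2.\tag{2.4}$$

For $|m|,|m'|\le n$, the operator $(1-P_j^{m'})T_jP_{j-1}^m$ is the product of
$$2^{m'}(\Gamma_j+2^{m'})^{-1/2},\qquad(\Gamma_j+2^{m'})^{-1/2}T_j\Gamma_{j-1}^{1/2},\qquad\Gamma_{j-1}^{1/2}(\Gamma_{j-1}+2^m)^{-1}.$$
These have norms at most $2^{m'/2}$, $B$ and $2^{-m/2}$. Also $0\le E_j^{m'}\le1-P_j^{m'+1}$, and these two operators commute. Therefore $\|E_j^{m'}T_jP_{j-1}^m\|\le2B$ whenever $|m|\le n$ and $-n-1\le m'\le\min(m,n-1)$.

For such $m,m'$ and for $\|h\|,\|h'\|\le1$ we claim
$$\sum_j|\langle T_jP_{j-1}^mh,E_{j-1}^{m'}h'\rangle|\le2KB+CS\log K.\tag{2.5}$$
With $E_j^{m'}$ in place of $E_{j-1}^{m'}$ the sum is at most $2KB$. By (2.4), this replacement costs at most $2(\sum_j\|T_jP_{j-1}^mh\|^2)^{1/2}$.

The binary expansion of $j-1$ writes $P_{j-1}^mh$ as $P_0^mh$ plus, for each $0\le\nu\le\log K$, at most one increment $(P^m_{(i+1)2^\nu}-P^m_{i2^\nu})h$. All these vectors have the form in (iii). For fixed $\nu$ there are at most $K$ increments, so by (iii) and (2.4) they contribute at most $\sqrt2S$ to the square function. This proves (2.5).

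Now drop the subscript $j-1$ from $P$ and $E$. Telescoping gives
$$\begin{aligned}\langle T_jP^{-n}f,g\rangle={}&\langle T_jP^nf,P^ng\rangle+\langle T_jP^{-n}f,E^{-n-1}g\rangle\\&+\sum_{m=-n}^{n-1}\big(\langle T_jP^mf,E^mg\rangle+\langle T_jP^{m+1}g,E^mf\rangle\big).\end{aligned}$$
Since $f\otimes f\le\Gamma_{j-1}$, we have $\|f-P^{-n}f\|\le2^{-n/2}\le2X^{-2}$. By (i), $\|P^nf\|^2\le2^{-n}\langle\Gamma_Kf,f\rangle\le2X^{-3}$. These two errors contribute $O(1)$ for each $j$. The other $O(\log X)$ terms are covered by (2.5). ∎

The next lemma replaces an arbitrary bounded input by an explicit one.

**Lemma 4.** *Let $U,V$ be integral operators in a variable of $\mathbb T$, depending on a parameter $z$; $V$ may be the identity. Let $t\le1/8$ be a power of two. Suppose that for each $(y',z)$ the kernel $(VU)(y',y,z)$ vanishes for $y$ outside an arc of length $6t$. Then*
$$|VUf|\le\frac{\|f\|_\infty}{t}\int_0^{8t}|Vv_\alpha|\,d\alpha,\qquad v_\alpha(y',z)=t\sum_{y\in\alpha+8t\mathbb Z\,\subset\,\mathbb T}U(y',y,z).$$

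*Proof.* We have $|VUf(y',z)|\le\|f\|_\infty\int|(VU)(y',y,z)|\,dy$, and at most one $y$ in each coset contributes. ∎

## 3. A triangular estimate in operator norm

**Proposition 5.** *Let $\eta>0$ and $D\ge N$. Take an admissible family of length at most $N$ with smallest scale $t_*$. Suppose that $\|\Theta\|_{[t_*]}\le1$ and $\|\Theta\|_\infty\le D$, and put*
$$U_lf(p,s)=\int\Theta(p,q)\psi_l(p+q+s)f(q,s)\,dq.$$
*Then for $\|f\|_\infty\le D$,*
$$\Big\|\sum_lU_lf\Big\|_2\le N^\eta(\log D)^{C_\eta}(\|f\|_2+1/D).$$

*Proof.* **Step 1: preparation.** Splitting into $O(\log D)$ subfamilies, we may assume $t_{l+1}\le D^{-2}t_l$. We append one auxiliary last scale with the same property. Call $v(q,s)$ *$l$-flat* if it is constant in $s$ on dyadic arcs of length $t_l$. For an interval $J=[a,b]$ of indices put $U_J=\sum_{l\in J}U_l$. Then
$$\|U_l\|_{2\to2}\le C,\qquad\|U_Jv\|_2\le C\|v\|_2\quad\text{for $a$-flat }v.\tag{3.1}$$

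The first bound follows from (2.3), since for fixed $s$ each row or column contains only $O(1)$ contributing squares.

For the second, fix a dyadic arc $Y$ of length $t_a$, on which $v(q,s)=u(q)$. By bounded overlap we may assume that $u$ is supported in one dyadic arc of length $t_a$. For $s\in Y$ the output then lives on a union $P$ of four such arcs. The function $\phi(t)=t_b^{-1}e^{-t/t_b}1_{[0,t_b]}(t)$ satisfies $|\hat\phi(k)|\ge C^{-1}(1+t_b|k|)^{-1}$. Plancherel's theorem in $s$, together with (2.1) and (2.2), gives
$$\begin{aligned}\int_P\int_{\mathbb T}|U_Ju|^2\,ds\,dp&\le C\int_{\mathbb T}\int_P\Big|\int\Theta(p,q)u(q)\phi(q+s)\,dq\Big|^2dp\,ds\\&\le Ct_at_b\|\phi\|_2^2\|u\|_2^2\le C|Y|\,\|u\|_2^2.\end{aligned}$$
This proves (3.1).

Now modify $U_l$: in its kernel, replace $s$ by the left endpoint of the dyadic arc of length $t_{l+1}$ containing $s$. This changes $U_l$ by at most $4/D$ in operator norm. So it suffices to treat the modified operators, and (3.1) still holds. The modified $U_J$ maps $(b+1)$-flat functions to $(b+1)$-flat functions, and has norm at most $D^2$ on $L^2$ and on $L^\infty$.

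Adjoints have the same form. From now on $U_l$ and $U_J$ denote the symmetrizations.

**Step 2: two uses of Lemma 3.** For $\Delta\ge D$ let $\mathcal F_\Delta=\{f:\|f\|_2\le1,\ \|f\|_\infty\le\Delta\}$. Note that
$$\|h\|_\infty\le\sqrt\Delta\quad\Longrightarrow\quad h/\max(\|h\|_2,\Delta^{-1/2})\in\mathcal F_\Delta.\tag{3.2}$$
Put $M(L,\Delta)=1+\sup\{\|U_Jf\|_2:|J|\le L,\ f\in\mathcal F_\Delta\}$.

Fix $2\le K\le N$ and an interval $J$ of length at most $KL$. Cut $J$ into consecutive blocks $J_1,\dots,J_K$ of length at most $L$. Put $T_j=U_{J_j}$ and
$$S(\Delta)=K^2+\sup_{f\in\mathcal F_\Delta}\Big(\sum_j\|T_jf\|_2^2\Big)^{1/2}.$$
We claim that, with $\log\Delta'=C(\log\Delta)^2$, every $f\in\mathcal F_\Delta$ satisfies
$$\|U_Jf\|_2\le C(\log\Delta)^2S(\Delta'),\qquad\sum_j\|T_jf\|_2^2\le C(\log\Delta)^2M(L,\Delta')S(\Delta').\tag{3.3}$$

To prove this we apply Lemma 3 to the operators $T_j^\nu$, for $\nu=1$ and $\nu=2$. Take $X=\Delta^{C_1}$ and $k=\lceil C_2\log\Delta\rceil$. Choose $C_1$, then $C_2$, then the constant in $\Delta'$, sufficiently large. Every function below, including those in (iii), is bounded by $\Delta^{Ck}\le\sqrt{\Delta'}$. Thus (3.2) applies to it with $\Delta'$.

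For a word of length $1\le r\le k+1$ write
$$T_{j_r}^\nu\cdots T_{j_1}^\nu f=\sum_{l\in J_{j_1}}VU_lf',\qquad V=T_{j_r}^\nu\cdots T_{j_2}^\nu,\qquad f'=T_{j_1}^{\nu-1}f.$$
Here $\|f'\|_\infty\le\Delta^3$. Since $V$ involves only scales finer than $t_l$, each at most twice, Lemma 4 applies to each component with $t=t_l$. The resulting functions $v_\alpha$ are bounded by $D$ and are $(l+1)$-flat.

When $V$ is applied to $v_\alpha$, the input of each factor $T_j^\nu$ is $(\min J_j)$-flat. We bound the first application of $T_j$ by (3.1), and the second, if there is one, by $M(L,\Delta')$. With $B_0=CM(L,\Delta')^{\nu-1}$ this yields
$$\|T_{j_r}^\nu\cdots T_{j_1}^\nu f\|_2\le C\Delta^5B_0^r.$$

For $B=2\sqrt KB_0$ we get $\sum_{|\omega|=r}\|u_\omega\|^2\le C\Delta^{10}4^{-r}$, which gives (i) and (ii). By (3.2), condition (iii) holds with $S=CM(L,\Delta')^{\nu-1}S(\Delta')$. Lemma 3, with $g=f$ when $\nu=2$, now proves (3.3).

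**Step 3: iteration.** Fix an integer $d\ge3/\eta$. Let $\Delta^*$ be the $(d+1)$-st iterate of $\Delta\mapsto\Delta'$, so that $\log\Delta^*\le(\log\Delta)^{C_d}$. Put $H=K^2+M(L,\Delta^*)$.

Trivially $S(\Delta^*)\le\sqrt KH$. For each earlier iterate $\Delta_1$, the second inequality of (3.3) gives
$$S(\Delta_1)/H\le C\log\Delta_1\cdot(S(\Delta_1')/H)^{1/2}.$$
Using this $d$ times, and then the first inequality of (3.3), we obtain
$$M(KL,\Delta)\le(\log\Delta)^{C_d}K^{2^{-d}}\big(K^2+M(L,\Delta^*)\big).$$
Take $K=\lceil N^{1/d}\rceil$ and iterate $d$ times, starting from $M(1,\cdot)\le C$. This gives $M(N,D^2)\le(\log D)^{C_d}K^3$. By (3.2) the proposition follows. ∎

## 4. Fields and their energy

Now let $n=3$. Let $N$ be a power of two, $D\ge N$ and $\ell=1+\log N$. We write $a\lessapprox b$ for $a\le(\log D)^Cb$. Replacing $D$ by $D^C$ does not change this relation.

Let $\Pi=\{\xi\in\mathbb T^4:\Sigma\xi=0\}$, with its probability measure. Put $\pi_ix=x-(\Sigma x)e_i$ and $e_{ij}=e_i-e_j$. We regard a function of $x_{\hat\imath}$ as a function on $\Pi$ evaluated at $\pi_ix$. On the support of $\psi_l(\Sigma x)$, the points $\pi_ix$ and $\pi_jx$ differ by $te_{ij}$ with $|t|\le t_l$.

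**Fields.** Let $I$ be a dyadic subinterval of $\{1,\dots,N\}$. A *field* on $I$ is a family $F=(F_J)$ of bounded functions on $\Pi$, indexed by the dyadic intervals $J\subset I$. Put
$$F^l=\sum_{J\ni l}F_J,\qquad|F|_l^2=\sum_{\max J\ge l}|F_J|^2,\qquad|F|=|F|_{\min I},\qquad\|F\|=\big\||F|\big\|_2 .$$
Then $|F^l|\le\sqrt\ell\,|F|_l$. For four fields define
$$\Psi_I(F_0,\dots,F_3)=\sum_{l\in I}\Psi_l(F_0^l,\dots,F_3^l).$$

*Random signs.* Let $\sigma_J$ be independent random signs. Put $F_\sigma=\sum_J\sigma_JF_J$ and $\sigma^l=\sum_{J\ni l}\sigma_J$. Then
$$F^l=\mathbb E(\sigma^lF_\sigma),\qquad|\sigma^l|\le\ell,\qquad\mathbb E|F_\sigma|^2=|F|^2.\tag{4.1}$$

*Restriction.* Let $\mathcal S(\xi)\subset I$ be an interval depending measurably on $\xi$. Split each $J\cap\mathcal S(\xi)$ into its at most $2\ell$ maximal dyadic intervals $J'$, and add $F_J(\xi)$ to the component $G_{J'}(\xi)$ of a new field $G$. Each $J'$ receives at most $\ell$ terms. Hence
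$$G^l=F^l1_{\{l\in\mathcal S\}},\qquad|G|_l\le2\ell|F|_l,\qquad G_J(\xi)=0\ \text{ unless }J\subset\mathcal S(\xi).\tag{4.2}$$
We call $G$ the restriction of $F$ to $\mathcal S$.

**Weights.** Define the self-adjoint averaging operators
$$A_l^{ij}h(\xi)=\tfrac12\int_{\mathbb R}h(\xi+t_lt\,e_{ij})e^{-|t|}\,dt.$$
An *$ij$-weight* is a sequence $(w^l)_{l\in I}$ of nonnegative functions, nondecreasing in $l$, such that
$$w^l(\xi+te_{ij})\le e^{|t|/t_l}w^l(\xi).\tag{4.3}$$
We set $w^{\min I-1}=0$. If $h_k\ge0$, then both $\max_{k\le l}A_k^{ij}h_k$ and $\sum_{k\le l}A_k^{ij}h_k$ are $ij$-weights. Put
$$\|F\|_w^2=\sum_J\int|F_J|^2w^{\max J}=\sum_l\int|F|_l^2(w^l-w^{l-1}).$$

**Energy.** With all indices $k,l$ in $I$, define
$$m_{ij}^l(G)=\max_{k\le l}A_k^{ij}|G|_k^2,\qquad\mathcal B_{ij}(F,G)=\int\max_l\big(A_l^{ij}|F|_l^2\cdot A_l^{ij}|G|_l^2\big),$$
$$\mathcal E(F_0,\dots,F_3)=\sum_{i<j}\mathcal B_{ij}(F_i,F_j).$$

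**Lemma 6.** *If $|F|,|G|\le D$ and $w=m_{ij}(G)$, then*
$$\mathcal B_{ij}(F,G)\lessapprox\|F\|_w^2+1/D,\qquad\|F\|_w^2\lessapprox\mathcal B_{ij}(F,G)+1/D.$$

*Proof.* Put $a_l=A_l^{ij}|F|_l^2$, $b_l=A_l^{ij}|G|_l^2$ and $\Phi=\max_la_lb_l\le D^4$.

Let $h=\sum_J|F_J|^2w^{\max J}$, so that $h\ge|F|_l^2w^l$ for all $l$. Cut the integral defining $a_l$ at $|t|=5\log D$ and use (4.3). This gives
$$\Phi\le C(\log D)\,\mathcal Mh+1/D,$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator in the direction $e_{ij}$. Thus $|\{\Phi>s\}|\lessapprox\|h\|_1/s$ for $s\ge2/D$. Integrating over $s\le D^4$ proves the first bound.

For the second, parametrize each circle in the direction $e_{ij}$ by $\xi_i$. Let $\bar b_l$ be the average of $b_l$ over dyadic arcs of length $t_l$. It is within a factor $e$ of $b_l$. Put
$$\bar w^l=\max_{k\le l}\bar b_k,\qquad E_{l,s}=\{\bar w^{l-1}\le s<\bar w^l\}.$$
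For fixed $s$ these sets are disjoint. The set $E_{l,s}$ is a union of dyadic arcs of length $t_l$, and $b_l>s/e$ on it. Therefore
$$\sum_l\int_{E_{l,s}}|F|_l^2\le C\sum_l\int_{E_{l,s}}a_l\le\frac Cs\int\Phi.$$
The left side is also at most $D^2$, and its integral over $0<s<D^2$ is at least $\|F\|_w^2/e$. Split that integral at $s=D^{-3}$. ∎

## 5. Ordered products in degree three

Let $|I|=KL$ with $K\ge2$, and cut $I$ into consecutive blocks $I_1,\dots,I_K$ of length $L$. Call a field *short* if $F_J=0$ whenever $|J|>L$. Restrictions of short fields are short.

**Proposition 7.** *Let $\eta>0$ and $\mu_0,\mu_1\in[1/D,D]$. Let $F_2,F_3$ be fields with $|F_2|,|F_3|\le D$ and*
$$A_l^{ij}|F_j|_l^2\le\mu_i\qquad(i\in\{0,1\},\ j\in\{2,3\},\ l\in I).\tag{5.1}$$
*Let $\chi^l:\Pi\to[0,1]$ be nonincreasing in $l$, with*
$$|\chi^l(\xi+te_{01})-\chi^l(\xi)|\le D^{-10K}\qquad(|t|\le2t_l).\tag{5.2}$$
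*For fields $f,g$ put*
$$\mathcal L(f,g)=(\mu_0\mu_1)^{-1/2}\sum_{l\in I}\Psi_l(\chi^lf^l,g^l,F_2^l,F_3^l).$$
*Suppose that $|\mathcal L(f,g)|\le S\|f\|\|g\|$ whenever $f$ or $g$ is short. Then for all fields $f,g$ with $|f|\le D$,*
$$|\mathcal L(f,g)|\lessapprox\big(S+N^\eta(K\log D)^{C_\eta}\big)(1+\|f\|)\|g\|.$$

*Proof.* Write $x=(y,y',p,q)$ and define
$$U_l\Theta(y',p,q)=(\mu_0\mu_1)^{-1/2}\int\Theta(y,p,q)F_2^l(y,y',q)F_3^l(y,y',p)\psi_l(\Sigma x)\,dy.$$
The kernel is bounded by $D^4|\psi_l|$. For constants $|c_l|\le1$ put
$$W_j=\sum_{l\in I_j}\chi^lU_l,\qquad W_j^c=\sum_{l\in I_j}c_lU_l.$$
These operators have norm at most $D^5$ on $L^1$, $L^2$ and $L^\infty$. The adjoint of $W_j^c$ has the same form, with the indices $0$ and $1$ exchanged.

For functions of three variables let $\|\Theta\|_{[t]}=\sup_y\|\Theta(y,\cdot,\cdot)\|_{[t]}$. Put $\Delta=D^{20K}$ and $\beta=N^\eta(\log\Delta)^{C_\eta}$, with $C_\eta$ sufficiently large.

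**Step 1: one factor.** Let $I_j=[a,b]$. Suppose $\|\Theta\|_{[t_b]}\le1$ and $|\Theta|\le\Delta$, and let $\Theta'=W_j^c\Theta$. We claim that there is a set $Z$ of measure at most $1/\Delta$ such that
$$\|\Theta'1_{\mathbb T^3\setminus Z}\|_{[t_a]}\le\kappa:=(\mu_0/\mu_1)^{1/2}\beta.\tag{5.3}$$

Put $t=t_a$. Fix a dyadic arc $Y'$ and a dyadic square $Q=P\times P'$, all of side $t$. Let
$$Z'=\{y'\in Y':\|\Theta'(y',\cdot,\cdot)1_Q\|_{\rm op}>\kappa t\},\qquad|Z'|=\zeta t.$$
It suffices to show $\zeta\le1/\Delta$. Suppose otherwise.

Choose measurable $g(y',p)$ and $h(y',q)$, supported in $Z'\times P$ and $Z'\times P'$, such that for $y'\in Z'$
$$\int g^2dp\le t,\qquad\int h^2dq\le t,\qquad\iint\Theta'gh\,dp\,dq\ge\kappa t^2.$$
Since $|\Theta'|\le\Delta^6$ and $\kappa\ge1/\Delta$, deleting the values $|h|>2\Delta^7$ changes the last integral by at most $\kappa t^2/2$. So we may assume
$$|h|\le2\Delta^7,\qquad\iiint\Theta'gh\ge\tfrac12\kappa\zeta t^3.\tag{5.4}$$

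Insert the definition of $\Theta'$. Only $y$ in an arc $Y$ of length $5t$ contribute. Expand $F_2^l$ and $F_3^l$ by (4.1), with independent signs $\sigma,\sigma'$, keeping only the components with $\max J\ge a$.

For fixed $y,\sigma,\sigma'$, the integral in $(y',p,q)$ is a form covered by Proposition 5. Its data are $s=y+y'$, the function $\Theta(y,\cdot,\cdot)1_Q$, and the kernels $c_l\sigma^l\sigma'^l\psi_l$, which are admissible after division by $\ell^2$. Translate and dilate so that $Q$ becomes $[0,1/8)^2$; no wrap-around occurs. Proposition 5, with $\Delta^{10}$ in place of $D$, bounds the integral by
$$(\mu_0\mu_1)^{-1/2}N^\eta(\log\Delta)^{C'_\eta}\,\|gF_{3,\sigma'}\|_{L^2(dy'dp)}\big(\|hF_{2,\sigma}\|_{L^2(dy'dq)}+t/\Delta\big),$$
where $C_\eta'$ does not depend on our choice of $\beta$.

Varying $y$ moves $\pi_3x$ in the direction $e_{03}$. Hence (5.1) gives
$$\mathbb E\int_Y\|gF_{3,\sigma'}\|_2^2\,dy=\iint g^2\int_Y|F_3|_a^2\,dy\,dy'dp\le C\mu_0\zeta t^3.$$
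The same bound holds for $hF_{2,\sigma}$. Also $|Y|(t/\Delta)^2\le5\mu_0\zeta t^3$. By Cauchy–Schwarz,
$$\iiint\Theta'gh\le C(\mu_0/\mu_1)^{1/2}N^\eta(\log\Delta)^{C'_\eta}\zeta t^3.$$
This contradicts (5.4) when $C_\eta$ is large, and proves (5.3).

**Step 2: products without cutoffs.** For $\omega=(j_1<\dots<j_r)$, let $W_\omega^c$ be an alternating product of the $W^c_{j_i}$ and their adjoints, with $j_1$ applied first. We claim
$$\|W_\omega^cf\|_1\le D^C\beta^r\qquad\text{for functions }|f|\le D^2.\tag{5.5}$$
By symmetry it suffices to bound $VU_lf$, where $l\in I_{j_1}$ and $V$ is the product of the other factors.

Let $|g|\le1$. In $V^*g$ the blocks act from fine to coarse. Since $\|\cdot\|_{[t]}$ is nonincreasing in $t$, we can apply (5.3) repeatedly, normalizing the input and discarding the exceptional set each time. The factors $(\mu_0/\mu_1)^{\pm1/2}$ alternate, so their partial products lie in $[1/D,D]$. In particular each normalized input is bounded by $D^{5K+1}\le\Delta$. We obtain
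$$V^*g=\Theta+\Theta_{\rm err},\qquad\|\Theta\|_{[t_l]}\le D\beta^r,\qquad\|\Theta_{\rm err}\|_1\le KD^{5K}/\Delta\le1.$$

Apply Lemma 4 to $VU_l$, with $t=t_l$ and $z=(p,q)$. The resulting functions are
$$v_\alpha=(\mu_0\mu_1)^{-1/2}\,t_l\sum_{y\in\alpha+8t_l\mathbb Z}F_2^l(y,y',q)F_3^l(y,y',p)\psi_l(\Sigma x).$$
For fixed $y'$, at most one term is nonzero on a given dyadic square of side $t_l$. Hence $|v_\alpha|\le D^4$, and (2.3) gives $|\langle v_\alpha,\Theta\rangle|\le CD^4\|\Theta\|_{[t_l]}$. Taking the supremum over $g$ yields $\|Vv_\alpha\|_1\le CD^5\beta^r$, and (5.5) follows.

**Step 3: inserting the cutoffs.** Define $W_\omega$ in the same way from the $W_j$. Viewed on $\Pi$, the operators $U_l$ and $U_l^*$ move points by at most $t_l$ in the direction $e_{01}$. The scales in $W_\omega f(\xi)$ are ordered, so each $\chi^l$ in this expression is evaluated at a point $\xi+te_{01}$ with $|t|\le2t_l$. By (5.2), evaluating all of them at $\xi$ instead causes an error of at most $KD^{-10K}D^{5K+2}\le1$.

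The sequence $l\mapsto\chi^l(\xi)$ is an average of indicators of initial segments of $I$. Therefore $\chi^l=\sum_{J\ni l}\gamma_J$ with $\sum_J|\gamma_J|\le\ell$. By (4.1),
$$\chi^l=\mathbb E(\sigma^l\gamma_\sigma),\qquad|\sigma^l|,|\gamma_\sigma|\le\ell.$$
Use independent signs for the $r$ factors, and apply (5.5) with $c_l=\sigma^l/\ell$. This gives
$$\|W_\omega f\|_1\le D^C(\ell^2\beta)^r\qquad\text{for }|f|\le D^2.\tag{5.6}$$

**Step 4: conclusion.** Let $T_j$ be the symmetrization of $W_j$. Test the hypothesis on a field whose only component is at $I$, and a field whose only components are at $I_1,\dots,I_K$. This gives $\sum_j\|T_jh\|_2^2\le S^2\|h\|_2^2$.

Apply Lemma 3 with $k=K$, $B=2\sqrt K\ell^2\beta$ and $X=D^C$. Condition (i) follows from (5.6). For functions $f,g$ with $|f|\le D^2$ we obtain
$$\sum_j|\langle f,W_jg\rangle|\lessapprox(S+K^2\beta)(1+\|f\|_2)\|g\|_2.\tag{5.7}$$

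Finally let $f,g$ be fields. The hypothesis handles their components with $|J|\le L$, so assume that only components with $|J|>L$ are present. Expand both fields by (4.1), using only those $J$. Then $\sigma^l$ is constant on each block, and $|f_\sigma|\le D^2$. Apply (5.7) and average. ∎

## 6. Induction on the number of scales

Fix $\eta>0$ and a power of two $K$ larger than a suitable absolute constant. In Lemmas 8 and 9 we assume
$$t_{l+1}\le2^{-K^2}t_l,\qquad\log D\le\sqrt K.\tag{6.1}$$

Let $M(L,D)$ be the supremum of $|\Psi_I(F_0,\dots,F_3)|$ over dyadic $I$ of length $L$ and fields with $|F_i|\le D$ and $\mathcal E\le1$. Let $M_\nu(L,D)$ be the same supremum for $|I|=KL$, with at least $\nu$ of the four fields short. Thus $M_0(L,D)=M(KL,D)$.

**Lemma 8.** *We have $M(1,D)\le C$ and $M_3(L,D)\lessapprox M(L,D^3)$.*

*Proof.* The kernel $\phi=\frac12e^{-|t|}$ satisfies $\phi\le2\phi*\phi$. So, for a single scale, Cauchy–Schwarz gives
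$$|\Psi_l|^2\le C\int|F_0|^2A_l^{01}|F_1|^2\int|F_2|^2A_l^{23}|F_3|^2\le C\,\mathcal B_{01}\mathcal B_{23}.$$

For the second claim, a field $F$ on $I$ induces a field $F^{(k)}$ on the block $I_k$: keep the components with $J\subsetneq I_k$, and put $F^{(k)}_{I_k}=\sum_{J\supseteq I_k}F_J$. For $l\in I_k$ this preserves $F^l$, and $|F^{(k)}|_l^2\le\ell|F|_l^2$.

Let $\mathcal E_k$ be the energy of the four induced fields. Multiplying each of them by $(\mathcal E_k+1/D)^{-1/4}$ shows that
$$|\Psi_I|\le M(L,D^3)\sum_k(\mathcal E_k+1/D).$$
Every pair $F_i,F_j$ contains a short field, say $F_i$. Using Lemma 6 in both directions,
$$\sum_k\mathcal B_{ij}(F_i^{(k)},F_j^{(k)})\lessapprox1+\sum_k\|F_i^{(k)}\|^2_{m_{ij}(F_j^{(k)})}\le1+\ell\|F_i\|^2_{m_{ij}(F_j)}\lessapprox1.$$
Hence $\sum_k\mathcal E_k\lessapprox1$. ∎

**Lemma 9.** *For $\nu=0,1,2$,*
$$M_\nu(L,D)\lessapprox M_{\nu+1}(L,D^C)+N^\eta(K\log D)^{C_\eta}.$$

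*Proof.* Let $|F_i|\le D$ and $\mathcal E\le1$. By symmetry we may assume that $\nu$ of the fields $F_2,F_3$ are short. Put $M'=1+M_{\nu+1}(L,D^C)$, with $C$ large. Throughout this proof $i\in\{0,1\}$ and $j\in\{2,3\}$.

**Step 1: arranging (5.1).** Let $w_{ij}=D^{-2}+m_{ij}(F_j)$. These weights take values in $[D^{-2},2D^2]$. By Lemma 6, $\|F_i\|_{w_{ij}}\lessapprox1$. Given four powers of two $\lambda_{ij}$, define:

- $G_i$ as the restriction of $F_i$ to $\{l:\lambda_{ij}\le w_{ij}^l<2\lambda_{ij}\text{ for }j=2,3\}$;
- $G_j$ as the restriction of $F_j$ to $\{l:w_{ij}^l<6\lambda_{ij}\text{ for }i=0,1\}$.

By (4.3), once $F_0,F_1$ have been restricted, restricting $F_2,F_3$ does not change the form. Hence $\Psi_I(F)$ is a sum of $O((\log D)^4)$ forms $\Psi_I(G)$. Fix one of them.

For $h\ge0$, an arc of length $t_l$ in the direction $e_{ij}$ that meets $\{A_l^{ij}h\le\lambda\}$ has $h$-mass at most $2e\lambda t_l$. Therefore
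$$A_l^{ij}\big(h1_{\{A_l^{ij}h\le\lambda\}}\big)\le C\lambda\quad\text{everywhere}.$$
Put $\lambda_i=C\ell^2(\lambda_{i2}+\lambda_{i3})\in[D^{-C},D^C]$. Using (4.2), we find
$$A_l^{ij}|G_j|_l^2\le\lambda_i,\qquad\lambda_i\|G_i\|^2\lessapprox1,\qquad\mathcal B_{01}(G_0,G_1)+\mathcal B_{23}(G_2,G_3)\lessapprox1.\tag{6.2}$$
All four new fields are bounded by $D^3$. From now on write $\Psi(f,g)=\Psi_I(f,g,G_2,G_3)$ and $A_l=A_l^{01}$.

**Step 2: a bound in lattice norms.** Put
$$u_{0,l}=\frac1{u_{1,l}}=\Big(\frac{A_l|G_1|_l^2+D^{-6}}{A_l|G_0|_l^2+D^{-6}}\Big)^{1/2},\qquad\rho_i(f)^2=\lambda_i\|f\|^2+\big\|\max_lu_{i,l}A_l|f|_l^2\big\|_2 .$$
Then $u_{i,l}\in[D^{-C},D^C]$, and (6.2) gives $\rho_i(G_i)\lessapprox1$. We claim
$$|\Psi(f,g)|\lessapprox M'\rho_0(f)\rho_1(g)\qquad\text{if $f$ or $g$ is short}.\tag{6.3}$$

Let $\rho_0(f),\rho_1(g)\le1$, and let $f'=f1_{\{|f|>H\}}$. The function $A_l|f'|_l$ has $L^1$ norm at most $\|f\|^2/H\le D^C/H$. Its $L^4$ norm is at most $\|A_l|f|_l^2\|_2^{1/2}\le D^C$. So its $L^2$ norm is at most $D^CH^{-1/3}$, and
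$$|\Psi(f',g)|\le D^C\|g\|\sum_l\big\|A_l|f'|_l\big\|_2\le D^CH^{-1/3}.$$
The same argument applies to $g$. Taking $H$ to be a large fixed power of $D$, we may assume $|f|,|g|\le H$.

By Cauchy–Schwarz, $\mathcal B_{01}(f,g)\le1$. By Lemma 6 and (6.2), the other five terms of $\mathcal E(f,g,G_2,G_3)$ are $\lessapprox1$. At least $\nu+1$ of these fields are short, so (6.3) follows.

**Step 3: a bound in Hilbert norms.** Let $\mathcal A$ be the set of sequences $\alpha=(\alpha_l)_{l\in I}$ of nonnegative functions with $\|\sum_l\alpha_l\|_2\le1$. It is convex and weakly compact. For $\alpha\in\mathcal A$ define the $01$-weights
$$w_i^l(\alpha)=\lambda_i+\sum_{k\le l}A_k(\alpha_ku_{i,k}).$$
By duality, $\rho_i(f)=\max_{\alpha\in\mathcal A}\|f\|_{w_i(\alpha)}$.

Grothendieck's inequality [P] states that every bounded bilinear form $b$ on a product of two $L^\infty$ spaces satisfies
$$\Big|\sum_kb(a_k,a_k')\Big|\le C\|b\|\,\Big\|\sum_ka_k^2\Big\|_\infty^{1/2}\Big\|\sum_ka_k'^2\Big\|_\infty^{1/2}.$$
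Take finitely many fields $f_k,g_k$, with all $f_k$ short, and regard them as functions of $(\xi,J)$. Put $\bar f=(\sum f_k^2)^{1/2}$ and $\bar g=(\sum g_k^2)^{1/2}$. Apply the inequality to $b(a,a')=\Psi(a\bar f,a'\bar g)$. By (6.3) we get
$$\sum_k\Psi(f_k,g_k)\le(\log D)^CM'\max_{\alpha,\alpha'\in\mathcal A}\sum_k\big(\|f_k\|_{w_0(\alpha)}^2+\|g_k\|_{w_1(\alpha')}^2\big).$$

Before the maximum is taken, the differences of the two sides form a convex cone of weakly continuous affine functions of $(\alpha,\alpha')$. Each of them is nonnegative somewhere. By the minimax theorem, a single pair $(\alpha,\alpha')$ makes all of them nonnegative.

Repeat this with the $g_k$ short, average the two resulting pairs, and use homogeneity. We obtain $01$-weights $w_0,w_1$ such that
$$|\Psi(f,g)|\lessapprox M'\|f\|_{w_0}\|g\|_{w_1}\qquad\text{if $f$ or $g$ is short}.\tag{6.4}$$
They also satisfy $w_i^l\ge\lambda_i$, $\|w_i^{\max I}\|_1\le D^C$ and $\|G_i\|_{w_i}\lessapprox1$.

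**Step 4: removing the weights.** Split $G_i$ into its restrictions to $\{l:\mu_i\le w_i^l<2\mu_i\}$, where $\mu_i\in\{\lambda_i,2\lambda_i,4\lambda_i,\dots\}$. By Chebyshev's inequality, the part with $\mu_i>D^{C'}$ lives on a set of measure at most $D^{C-C'}$. For large $C'$ it contributes at most $1$ to $\Psi(G_0,G_1)$.

There remain $O((\log D)^2)$ pairs of pieces. Fix one pair $f_*,g_*$, with levels $\mu_0,\mu_1$. Then
$$\mu_0\|f_*\|^2+\mu_1\|g_*\|^2\lessapprox1.$$

Define the $01$-weight $v^l=\max(w_0^l/\mu_0,w_1^l/\mu_1)$. Let $\vartheta$ equal $1$ on $[0,6]$, equal $0$ on $[7,\infty)$, and be linear in between. Put $\chi^l=\vartheta(v^{l-1})$. By (4.3) and (6.1), the left side of (5.2) is at most $14\cdot2^{-K^2}$. Thus (5.1) and (5.2) hold for $G_2,G_3$, with $D^C$ in place of $D$. Let $\mathcal L$ be the corresponding form.

If $f_*^l(\pi_0x)g_*^l(\pi_1x)\psi_l(\Sigma x)\ne0$, then $v^l(\pi_0x)\le2e<6$, and so $\chi^l(\pi_0x)=1$. Hence
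$$\Psi(f_*,g_*)=\mathcal L(\sqrt{\mu_0}\,f_*,\sqrt{\mu_1}\,g_*).$$
The lemma will follow from Proposition 7 once we verify its hypothesis with $S\lessapprox M'$.

Let $f$ or $g$ be short. Write $\chi^l=\int_0^11_{\{\chi^l>s\}}ds$ and use (4.2). It then suffices to prove
$$|\Psi(f,g)|\lessapprox M'\sqrt{\mu_0\mu_1}\,\|f\|\|g\|\tag{6.5}$$
when $f^l$ vanishes on $\{v^{l-1}\ge7\}$. Split $f$ into its restrictions to $\{l:v^l\le60\}$ and $\{l:v^l>60\}$.

In the first part, (4.3) lets us restrict $g$ to $\{l:v^l\le180\}$ without changing the form. For these restricted fields, (6.4) and (4.2) give (6.5).

In the second part, (4.3) shows that both $\pi_0x$ and $\pi_1x$ lie in $E_l=\{v^{l-1}<20<v^l\}$ whenever the integrand at scale $l$ is nonzero. The sets $E_l$ are disjoint. Apply Cauchy–Schwarz at each scale, pairing $f$ with $G_2$ and $g$ with $G_3$. By (6.2), this part is at most
$$C\ell\sqrt{\lambda_0\lambda_1}\sum_l\|f^l1_{E_l}\|_2\|g^l1_{E_l}\|_2\lessapprox\sqrt{\mu_0\mu_1}\,\|f\|\|g\|.$$
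This proves (6.5) and the lemma. ∎

**Proposition 10.** *Let $\varepsilon>0$. For every admissible family of length $N$ on $\mathbb T$, and all functions with $|F_i|\le1$,*
$$\Big|\sum_l\Psi_l(F_0,\dots,F_3)\Big|\le C_\varepsilon N^\varepsilon\Big(\prod_i\|F_i\|_4+N^{-16}\Big).$$

*Proof.* If some $\|F_i\|_4<N^{-17}$, use Hölder's inequality. Otherwise normalize so that $\|F_i\|_4=1$ and $|F_i|\le N^{17}$.

Put $\eta=\varepsilon/2$. Under (6.1), Lemmas 8 and 9 give
$$M(KL,D)\lessapprox M(L,D^C)+N^\eta(K\log D)^{C_\eta}.\tag{6.6}$$
Choose an integer $d$ with $(C_\eta+3)/d\le\varepsilon/2$, and a power of two $K$ with $N^{1/d}\le K<2N^{1/d}$. We may assume that $N$ is large in terms of $\varepsilon$.

Split the family into $K^2$ subfamilies according to $l\bmod K^2$. Lengthen each to $K^d$ scales, keeping the separation in (6.1). Starting from $D=K^{17d}$, apply (6.6) $d$ times, with $K^d$ in place of $N$. Every value of $D$ that occurs has $\log D\le C_d\log K\le\sqrt K$, as required. We obtain
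$$M(K^d,K^{17d})\le C_\varepsilon K^{d\eta+C_\eta+1}.$$

Regard each $F_i$ as a field with a single component, at the full interval. The maximal theorem in $L^2$ gives $\mathcal B_{ij}\le C\|F_i\|_4^2\|F_j\|_4^2$, so $\mathcal E\le C$. Summing over the subfamilies bounds the form by $C_\varepsilon K^{d\eta+C_\eta+3}\le C_\varepsilon N^\varepsilon$. ∎

## 7. Proofs of the theorems

We return to real variables. Let $\Psi=\sum_{l=1}^N\Psi_l$ for an arbitrary admissible family.

### 7.1. Degree three

We claim that for $0<\varepsilon<1$,
$$|\Psi(F_0,\dots,F_3)|\le C_\varepsilon N^{2\varepsilon}\prod_i\|F_i\|_4.\tag{7.1}$$
Identify the hyperplane $\{\Sigma\xi=0\}$ with $\mathbb R^3$ through its last three coordinates. Then
$$\Psi_l=\iint F_0(\xi)\prod_{i=1}^3F_i(\xi-te_i)\,\psi_l(t)\,dt\,d\xi.$$

First suppose that $|F_i|\le1_{E_i}$ with $|E_i|<\infty$. Put $E=\bigcup E_i$ and $\Omega=\{\mathcal M1_E>N^{-12}\}$, where $\mathcal M$ is the uncentered maximal operator over cubes. Then $E\subset\Omega$ up to a null set, and $|\Omega|\le CN^{12}|E|$.

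Partition $\Omega$ into the maximal dyadic cubes $Q$ with $9Q\subset\Omega$. The cubes $3Q$ have bounded overlap. Write $F_0=\sum_QF_01_Q$.

*Scales $t_l\le\operatorname{side}(Q)$.* The other functions may be restricted to $3Q$. Dilate $Q$ to side $1/8$, periodize, and apply Proposition 10. By Hölder's inequality in $Q$, these terms contribute at most
$$C_\varepsilon N^\varepsilon\sum_Q\Big(\prod_i|E_i\cap3Q|^{1/4}+N^{-16}|Q|\Big)\le C_\varepsilon N^\varepsilon\prod_i|E_i|^{1/4}+C_\varepsilon N^{-3}|E|.$$

*Scales $t_l>\operatorname{side}(Q)$.* Fix $l$, and group the cubes $Q$ by their dyadic ancestor $Q'$ of side $t_l$. Since $9Q'\not\subset\Omega$, we have $|E\cap3Q'|\le CN^{-12}t_l^3$. The Loomis–Whitney inequality $\int_{\mathbb R^4}\prod_i|h_i(x_{\hat\imath})|\,dx\le\prod_i\|h_i\|_3$ bounds the contribution of scale $l$ by
$$t_l^{-1}\sum_{Q'}|E\cap3Q'|^{4/3}\le CN^{-4}|E|.$$

Altogether, $|\Psi|\le C_\varepsilon\big(N^\varepsilon\prod_i|E_i|^{1/4}+N^{-3}\max_i|E_i|\big)$. Trivially we also have $|\Psi|\le N\min_i|E_i|$. Since
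$$\big(N\min_i|E_i|\big)^{3/4}\big(N^{-3}\max_i|E_i|\big)^{1/4}\le\prod_i|E_i|^{1/4},$$
we conclude that $|\Psi|\le C_\varepsilon N^\varepsilon\prod_i|E_i|^{1/4}$.

For general $F_i$, use the decreasing rearrangement to write $F_i=\sum_{k\in\mathbb Z}F_{i,k}$. Here $F_{i,k}$ lives on a set of measure at most $2^k$, and
$$|F_{i,k}|\le2^{-k/4}a_{i,k},\qquad\sum_ka_{i,k}^4\le C\|F_i\|_4^4.$$
A geometric mean of the last estimate and the trivial one gives
$$|\Psi(F_{0,k_0},\dots,F_{3,k_3})|\le C_\varepsilon N^{2\varepsilon}\,2^{-\varepsilon(\max k_i-\min k_i)/4}\prod_ia_{i,k_i}.$$
Fix the differences $k_i-k_0$, apply Hölder's inequality in $k_0$, and then sum over the differences. This proves (7.1).

### 7.2. Raising the degree

The following is a black-box version of the Cauchy–Schwarz step in [DKT]. Suppose that, in degree $n-1$, every admissible family of length $N$ gives a form of norm at most $H\ge1$ on $L^{p_0}\times\dots\times L^{p_{n-1}}$. We show that in degree $n$ the norm on $L^{2p_0}\times\dots\times L^{2p_{n-1}}\times L^2$ is at most $C\sqrt{NH}$.

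Normalize $\|F_i\|_{2p_i}=1$ for $i<n$. For $x\in\mathbb R^n$ put
$$S_l(x)=\int\prod_{i<n}F_i(x_{\hat\imath},y)\,\psi_l(\Sigma x+y)\,dy.$$
By Minkowski's and Hölder's inequalities, $\|S_l\|_2\le1$. With $\tau=\Sigma x+y$,
$$\Big\langle S_m,\sum_{l>m}S_l\Big\rangle=\iiint\prod_{i<n}F_i(x_{\hat\imath},y)F_i(x_{\hat\imath},y+u)\,\psi_m(\tau+u)\sum_{l>m}\psi_l(\tau)\,dx\,dy\,du.$$
Replace $\psi_m(\tau+u)$ by $\psi_m(u)$. By Hölder's inequality for fixed $(\tau,u)$, the error is at most $\sum_{l>m}t_l\|\psi_m'\|_1\le2$.

For fixed $(y,u)$, what remains is a form of degree $n-1$. So the main term is at most
$$H\iint|\psi_m(u)|\prod_{i<n}\|F_i(\cdot,y)F_i(\cdot,y+u)\|_{p_i}\,dy\,du\le H.$$
Thus $\|\sum_lS_l\|_2^2\le CNH$, as claimed.

Starting from (7.1), induction on $n$ gives the bound $C_{n,\varepsilon}N^{1-2^{3-n}+\varepsilon}$ for the first tuple of Theorem 2(a).

### 7.3. Conclusion

Choose a smooth even function $\varphi$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Let $t_l$ run over the powers of two in $[r,R]$. Up to a constant factor, the kernels
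$$\frac{\varphi(t/t_l)-\varphi(2t/t_l)}{t}$$
form an admissible family of length $O(\log(R/r))$. Their sum differs from $t^{-1}1_{\{r\le|t|\le R\}}$ by $O(1)$ in $L^1$, and Hölder's inequality controls this difference. This proves Theorem 1, and Theorem 2(a) for the first tuple.

Let $\alpha=(1/p_i)$ correspond to that tuple. The estimate is invariant under permutations of the exponents, and the permutations of $\alpha$ average to $(\frac1{n+1},\dots,\frac1{n+1})$. Multilinear complex interpolation gives the rest of (a).

Finally, let $\alpha'$ be the tuple of reciprocals of (1.1). Then $2\alpha'-\alpha$ has nonnegative entries with sum $1$, so $\theta=1$ holds there. Interpolating halfway between this point and $\alpha$ proves (b). ∎
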